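\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ve}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\pl}{\parallel}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{\bf Asymptotic stability and motion of domain walls\\ in the coupled Gross--Pitaevskii equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Domain walls of the coupled Gross--Pitaevskii equations on the line are known to be orbitally stable. We prove that they are asymptotically stable in the energy space when the coupling constants are near the miscibility threshold, for any ratio of the two self-interactions. For arbitrary immiscible couplings we reach the same conclusion under one condition on the linearized ordinary differential equation. Without that condition, we express the position of the wall in terms of the initial data up to an error $O(t^{1/3})$, and we replace the known linear bound on its displacement by the optimal bound $O(t^{1/2})$.
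\end{abstract}

\section{Introduction}

Two Bose--Einstein condensates separate when the repulsion between them is strong enough, and the interface between them is a domain wall. This paper describes what happens to a slightly perturbed wall over long times.

We work with the system
\begin{equation}\label{GP}
i\partial_t\psi_k=-\partial_x^2\psi_k+\big(g_{k1}|\psi_1|^2+g_{k2}|\psi_2|^2-\mu_k\big)\psi_k,\qquad k=1,2,\quad x\in\RR,
\end{equation}
where $g_{11},g_{22}>0$, $g_{12}=g_{21}$, and
$$\mu_k=\sqrt{g_{kk}},\qquad h^2:=g_{12}-\sqrt{g_{11}g_{22}}>0,\qquad h>0 .$$
The terms $\mu_k\psi_k$ remove the time oscillation of the background, whose pressure has been scaled to one. The value $h=0$ is the miscibility threshold. The model case is $g_{11}=g_{22}=1$, $g_{12}=\gamma>1$. The conserved energy of $\Psi=(\psi_1,\psi_2)$ is
$$E(\Psi)=\int_\RR\Big(|\Psi'|^2+\tfrac12\big(\mu_1|\psi_1|^2+\mu_2|\psi_2|^2-1\big)^2+h^2|\psi_1|^2|\psi_2|^2\Big)dx .$$
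By a \emph{domain wall} we mean a nonnegative minimizer $U=(u_1,u_2)$ of $E$ subject to
$$U(+\infty)=(\mu_1^{-1/2},0),\qquad U(-\infty)=(0,\mu_2^{-1/2}).$$

Alama, Bronsard, Contreras and Pelinovsky \cite{ABCP} proved that domain walls exist and are orbitally stable in the distance
$$\rho(\Psi,U)=\sum_{k=1,2}\Big[\|\psi_k'-u_k'\|_{L^2}+\big\||\psi_k|-u_k\big\|_{L^2}+\|\psi_k-u_k\|_{L^\infty(-1,1)}\Big].$$
They also bounded the displacement of the wall linearly in time, and they conjectured asymptotic stability. In the model case, Contreras, Pelinovsky and Plum \cite{CPP} obtained orbital stability in a weighted space, with a linear bound on the phases as well. In that case the wall is unique up to translation \cite{AS,FSS}. To our knowledge, asymptotic stability has not been proved for any value of the couplings.

Given a solution with $\Psi(0)=\Psi_0$ and real functions $\alpha(t)$ and $\theta(t)=(\theta_1(t),\theta_2(t))$, we set
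\begin{equation}\label{eps}
\ve_k(x,t)=e^{-i\theta_k(t)}\psi_k(x+\alpha(t),t)-u_k(x),\qquad \delta=\big(E(\Psi_0)-E(U)\big)^{1/2}.
\end{equation}
Note that $\delta\to0$ as $\rho(\Psi_0,U)\to0$. We call $U$ \emph{asymptotically stable} if there are $\delta_0,\kappa,C>0$ such that every solution with $\rho(\Psi_0,U)<\delta_0$ admits $C^1$ functions $\alpha,\theta$ for which
\begin{gather}
\sup_{t\in\RR}\rho(U+\ve(t),U)\le C\delta,\label{A1}\\
\int_\RR\Big(\dot\alpha^2+|\dot\theta|^2+\int_\RR e^{-\kappa|x|}\big(|\ve|^2+|\partial_x\ve|^2\big)dx\Big)dt\le C\delta^2,\label{A2}\\
\lim_{t\to\pm\infty}\Big(|\dot\alpha(t)|+|\dot\theta(t)|+\|\ve(t)\|_{L^\infty(-R,R)}\Big)=0\quad\text{for every }R>0.\label{A3}
\end{gather}
No symmetry, extra regularity or extra decay is required of $\Psi_0$. Our main result is the following.

\begin{theorem}\label{main}
For every compact set $K\subset(0,\infty)^2$ there is $h_0>0$ such that, if $(g_{11},g_{22})\in K$ and $0<h<h_0$, every domain wall of \eqref{GP} is asymptotically stable. In particular, in the model case this holds for all $\gamma$ in an interval $(1,\gamma_0)$.
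\end{theorem}

The nonlinear part of the proof works for all couplings. Put $V_k=g_{k1}u_1^2+g_{k2}u_2^2-\mu_k$, so that $u_k''=V_ku_k$, and introduce the linearized operators
$$L_-=\operatorname{diag}(-\partial_x^2+V_1,\,-\partial_x^2+V_2),\qquad L_+=L_-+2\big(g_{kl}u_ku_l\big)_{k,l=1,2}.$$
The condition we need is:
\begin{enumerate}
\item[(S)] For every $\omega>0$, the only solution $p,q:\RR\to\RR^2$ of
$$L_+p=\omega q,\qquad L_-q=\omega p,\qquad p',q'\in L^2(\RR),$$
is $p=q=0$.
\end{enumerate}
It excludes embedded eigenvalues, and also those threshold resonances that emit no waves. If (S) fails, then $p\cos\omega t-iq\sin\omega t$ is a solution of the linearized flow that does not decay locally.

\begin{theorem}\label{criterion}
Let $g_{11},g_{22},h>0$ be arbitrary. Every domain wall satisfying {\rm(S)} is asymptotically stable.
\end{theorem}

\begin{remark}
We verify (S) only for small $h$, and $h_0$ is not explicit. Asymptotic stability for \emph{every} $\gamma>1$ therefore remains open. Theorem~\ref{criterion} reduces it to a question about a linear ordinary differential equation.
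\end{remark}

For the scalar Gross--Pitaevskii equation, asymptotic stability of dark and black solitons is due to B\'ethuel, Gravejat and Smets \cite{BGS} and to Gravejat and Smets \cite{GS}. Holmer and Malik \cite{HM} recently proved an estimate of the type \eqref{A2} for gray solitons. The arguments of \cite{BGS,GS} use a monotonicity formula, which relies on all radiation being faster than the soliton. This fails here, because each component has waves of arbitrarily small group velocity on the side where it is dilute.

We use instead a virial estimate at a large scale, following Kowalczyk, Martel and Mu\~noz \cite{KMM} and Martel \cite{Ma}. The idea of closing such an estimate with a linear smoothing bound is due to Cuccagna and Maeda \cite{CM}. Two things change in our setting. The virial functional must combine Cartesian variables on the dilute side with hydrodynamic variables on the dense side. The smoothing bound is replaced by a weaker inequality that follows from (S) by compactness.

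To verify (S) we pass to the limit $h\to0$. The limit of the profile was studied in the model case by Sourdis \cite{So}. Our change of unknowns in the limit problem is related to the factorizations in \cite{CGNT} and to the fluid variables in \cite{Kim}. The convexity argument above the threshold is a version of the positivity argument used for scalar equations by Collot, Germain and Pacherie \cite{CGP}.

Finally we turn to the position of the wall. Let $c_k=\sqrt{2\mu_k}$ be the two sound speeds, let $z_0=c_1/\mu_1+c_2/\mu_2$, and let $j=2\Im(\bar\psi_1\psi_1'+\bar\psi_2\psi_2')$ be the current.

\begin{theorem}\label{motion}
Let $g_{11},g_{22},h>0$ be arbitrary, and let $U$ be a domain wall. If $\rho(\Psi_0,U)$ is small enough, the parameters $\alpha,\theta$ of Proposition~\ref{orbital} satisfy \eqref{A1} and
\begin{equation}\label{sqrt}
|\alpha(t)-\alpha(s)|+|\theta(t)-\theta(s)|\le C\delta\,(1+|t-s|)^{1/2}.
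\end{equation}
Translate $\Psi_0$ so that $\alpha(0)=0$. Then $|\alpha(t)-\mathcal A(t)|\le C\delta(1+t)^{1/3}$ for $t\ge0$, where
$$z_0\mathcal A(t)=\int_{-c_2t}^{c_1t}j\,dx-c_1\int_{-\infty}^{c_1t}(|\psi_1|^2-u_1^2)\,dx+c_2\int_{-c_2t}^{\infty}(|\psi_2|^2-u_2^2)\,dx$$
and the integrands are evaluated on $\Psi_0$.
\end{theorem}

\begin{remark}\label{sharp}
The bound \eqref{sqrt} on $\alpha$ is optimal: for all large $T$ and all small $\delta$ there are data with $|\alpha(T)-\alpha(0)|\ge c\delta\sqrt T$. Moreover, for each $\nu\in(0,1/6)$ there are arbitrarily small perturbations for which $\alpha(t)$ grows like $t^{1/2-\nu}$. So convergence of $\alpha(t)$ cannot be added to Theorem~\ref{main}.
\end{remark}

Section 2 sets up the modulation and gives a quantitative form of orbital stability. The virial estimate is proved in Section 3, and Theorem~\ref{criterion} in Section 4. Section 5 verifies (S) near the miscibility threshold, which yields Theorem~\ref{main}. Section 6 contains the proofs of Theorem~\ref{motion} and Remark~\ref{sharp}.

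\section{Coercivity and Modulation}

We use the following facts from \cite[Theorems 2.1 and 3.1, Corollary 3.2]{ABCP}. A domain wall satisfies $u_1'>0>u_2'$ and converges exponentially to its limits. The operator $L_+$ is nonnegative on $L^2$, its kernel is spanned by $U'$, and its essential spectrum is bounded away from zero.

We call $x>0$ the \emph{dense} side of the first component and $x<0$ its \emph{dilute} side. For the second component the sides are reversed, and we omit arguments that follow by this reflection. Since $V_1(-\infty)=h^2/\mu_2>0$, the function $w_1=u_1'/u_1$ is bounded, and it is bounded below by a positive constant on $(-\infty,1]$. We set $w_2=u_2'/u_2$.

Fix $\kappa>0$ such that the following are $O\big((1+|x|)^{-1}e^{-2\kappa|x|}\big)$: the functions $U',U'',V_k'$ on $\RR$, the function $V_k$ on its dense side, and the function $u_k$ on its dilute side. We write $\langle\cdot,\cdot\rangle$ for the $L^2$ pairing and $\theta:U=(\theta_1u_1,\theta_2u_2)$.

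The Cauchy theory is standard; see \cite{Zh,Ge} and \cite[Theorem 1.3]{ABCP}. If $\Psi_*$ is a mollification of $\Psi_0$, then $\Psi-\Psi_*\in C(\RR;H^1)$. The solution depends continuously on $\Psi_0-\Psi_*\in H^1$, higher Sobolev regularity persists, and $E$ is conserved. We therefore derive identities involving time derivatives for $\Psi-\Psi_*\in C(\RR;H^3)$. The resulting inequalities extend to all solutions by approximation.

For $\Phi=(\phi_1,\phi_2)=U+\ve$ we write
$$\ve=p+iq,\qquad v_k=|\phi_k|-u_k,\qquad \eta_k=|\phi_k|^2-u_k^2,\qquad y_k=\ve_k'-w_k\ve_k=\phi_k'-w_k\phi_k .$$
Fix a nonzero $\chi_0\in C_c^\infty(-1,1)$ with $\chi_0\ge0$. The orthogonality conditions are
\begin{equation}\label{orth}
\langle p,\chi_0U'\rangle=\langle q_1,\chi_0u_1\rangle=\langle q_2,\chi_0u_2\rangle=0 .
\end{equation}
The next lemma plays the role of the coercivity estimate proved in \cite{CPP} for the model case.

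\begin{lemma}\label{coerc}
If $\rho(\Phi,U)$ is small enough and \eqref{orth} holds, then
\begin{equation}\label{co}
\|y\|_{L^2}^2+\|\ve'\|_{L^2}^2+\|v\|_{H^1}^2+\|\ve_1\|_{L^2(-\infty,1)}^2+\|\ve_2\|_{L^2(-1,\infty)}^2\le C\big(E(\Phi)-E(U)\big).
\end{equation}
\end{lemma}

\begin{proof}
Since $v$ is small in $L^2$ and $v'$ is bounded in $L^2$, the norm $\|v\|_{L^\infty}$ is small. The spectral properties of $L_+$ then give
$$E(U+v)-E(U)\ge c\|v\|_{H^1}^2-C\langle v,\chi_0U'\rangle^2 .$$
Let $m=\|\ve\|_{L^\infty(-1,1)}$. On $(-1,1)$ we have $v=p+O(m^2)$, so $\langle v,\chi_0U'\rangle=O(m^2)$. Next,
$$E(\Phi)-E(U+v)=\sum_k\int\big(|\phi_k'|^2-(|\phi_k|')^2\big),$$
$$|y_k|^2=|\phi_k'|^2-(|\phi_k|')^2+(v_k'-w_kv_k)^2 .$$
Hence $\|y\|_{L^2}^2+\|v\|_{H^1}^2\le C(E(\Phi)-E(U))+Cm^4$.

Because $(\ve_k/u_k)'=y_k/u_k$, there are constants $z_k$ with $\ve_k=z_ku_k+O(\|y\|_{L^2})$ on $(-1,1)$. By \eqref{orth}, $\Im z_k=O(\|y\|_{L^2})$. Also $\Re z_k=O(\|y\|_{L^2}+\|v\|_{H^1}+m^2)$. Thus $m\le C(\|y\|_{L^2}+\|v\|_{H^1})$, and the term $m^4$ can be absorbed.

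It remains to use the formula
$$\ve_1(x)=u_1(x)\Big(\frac{\ve_1(1)}{u_1(1)}+\int_1^x\frac{y_1}{u_1}\Big).$$
For $x<s\le1$ we have $u_1(x)/u_1(s)\le e^{-c(s-x)}$, so Young's inequality bounds $\|\ve_1\|_{L^2(-\infty,1)}$. For $x>1$ we get $|\ve_1(x)|\le C(m+\|y\|_{L^2})\sqrt x$, while $w_1$ decays exponentially. So $\ve_1'=y_1+w_1\ve_1$ is controlled in $L^2(\RR)$.
\end{proof}

\begin{prop}\label{orbital}
If $\rho(\Psi_0,U)$ is small enough, there are $C^1$ functions $\alpha,\theta$ such that, for all $t\in\RR$, the perturbation \eqref{eps} satisfies \eqref{orth}, the left side of \eqref{co} is at most $C\delta^2$, and
\begin{equation}\label{mod}
|\dot\alpha|+|\dot\theta|\le C\|\ve\|_{L^2(-1,1)} .
\end{equation}
In particular \eqref{A1} holds.
\end{prop}

\begin{proof}
At $U$, the Jacobian of \eqref{orth} with respect to $(\alpha,\theta)$ is diagonal and invertible. So the implicit function theorem defines $\alpha,\theta\in C^1$ as long as $\rho(\Phi(t),U)$ is small. Lemma~\ref{coerc} and conservation of energy then give $\rho(\Phi(t),U)\le C\delta$, and by continuity this persists for all $t$.

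Let $\Gamma_k=\sum_lg_{kl}\eta_l$. The modulated solution satisfies
\begin{equation}\label{Phi}
i\partial_t\phi_k=-\phi_k''+(V_k+\Gamma_k+\dot\theta_k)\phi_k+i\dot\alpha\phi_k' .
\end{equation}
Therefore
\begin{equation}\label{pq}
\partial_tp=L_-q+\dot\alpha U'+F,\qquad \partial_tq=-L_+p-\dot\theta:U+G,
\end{equation}
where $|F|+|G|\le C(|\ve|^2+|\dot\theta||\ve|+|\dot\alpha||\ve'|)$. Pairing \eqref{pq} with the test functions in \eqref{orth} gives \eqref{mod}.
\end{proof}

On its dense side we write $\phi_k=r_ke^{iS_k}$, where $r_k=u_k+v_k\ge u_k(0)/2$ and $|S_k(0,t)|\le C\delta$. There $y_k=e^{iS_k}(v_k'-w_kv_k+ir_kS_k')$. Consequently $S_k'$ is $O(\delta)$ in $L^2$, and
\begin{equation}\label{compare}
\Big|\,|\ve_k'|-\big(v_k'^2+r_k^2S_k'^2\big)^{1/2}\Big|\le2|w_k||\ve_k| .
\end{equation}
From \eqref{Phi} we obtain
\begin{align}
\partial_tq_k+\dot\theta_ku_k&=p_k''-V_kp_k-\Gamma_k(u_k+p_k)-\dot\theta_kp_k+\dot\alpha q_k',\label{qeq}\\
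\partial_tS_k+\dot\theta_k&=\frac{v_k''-V_kv_k}{r_k}-S_k'^2-\Gamma_k+\dot\alpha S_k' .\label{Seq}
\end{align}

We also need the local conservation laws. With $j_k=2\Im(\bar\psi_k\psi_k')$ and $j=j_1+j_2$, they read
\begin{equation}\label{cons}
\partial_t|\psi_k|^2+\partial_xj_k=0,\qquad\partial_tj+\partial_x\cT=0,
\end{equation}
where $\cT=4|\Psi'|^2-(|\Psi|^2)''+\sum_{k,l}g_{kl}|\psi_k|^2|\psi_l|^2$. For the wall itself $\cT\equiv1$. Hence, in the moving frame, $\partial_tj=\partial_x(\dot\alpha j-\cT)$ and
\begin{equation}\label{stress}
\cT-1=\sum_k\Big[4\big(|\phi_k'|^2-u_k'^2\big)-\eta_k''+2u_k^2\Gamma_k\Big]+\sum_{k,l}g_{kl}\eta_k\eta_l .
\end{equation}

\section{The Virial Estimate}

In this section we control the perturbation on a large scale $A$ by its size near the wall. Condition (S) is not used.

Let $R_0\ge1$ be a large constant depending only on $U$, fixed in Step 3 below. Choose $R_1>R_0$ and a smooth nondecreasing function $\chi_1$ such that
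$$\chi_1=0\text{ on }(-\infty,R_0],\qquad\chi_1=1\text{ on }[R_1,\infty),\qquad x\chi_1'\le\tfrac1{64}.$$
Put $\chi_2(x)=\chi_1(-x)$. Let $\ell\ge0$ be smooth and even, with $|\ell'|\le1$ and $\ell=|x|$ for $|x|\ge1$. Define
$$\zeta=e^{-\ell/A},\qquad a(x)=\int_0^x\zeta^2,\qquad a_k=a\chi_k,\qquad b_k=a(1-\chi_k),$$
and
$$\cN^2=\int e^{-\kappa|x|}|\ve|^2,\qquad \cD^2=\sum_k\int\Big[(1-\chi_k)|(\zeta\ve_k)'|^2+\chi_k\zeta^2\big(|\ve_k'|^2+v_k^2\big)\Big].$$
We take $A\ge8/\kappa$, and so large that $\zeta^2\ge\frac12$ on $[-R_1,R_1]$. Constants below do not depend on $A$. We have
\begin{equation}\label{weights}
\int e^{-\kappa|x|}|\ve'|^2+\int e^{-\kappa|x|/2}|\ve|^2\le C(\cD^2+\cN^2).
\end{equation}
The first bound follows from $\zeta^2\ge ce^{-\kappa|x|/4}$ and $|\zeta'|\le\zeta/A$. For the second, integrate $(\zeta\ve_k)'$ or $\ve_k'$ outwards from $\pm R_1$ to get $|\ve|\le C\zeta^{-1}(1+|x|)^{1/2}(\cD+\cN)$.

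\begin{prop}\label{virial}
There are $A_0,C_0$ such that, if $A\ge A_0$ and $\delta$ is small enough depending on $A$, then for all $T>0$
$$\int_{-T}^T\cD^2\,dt\le C_0\int_{-T}^T\cN^2\,dt+C_0A\delta^2 .$$
\end{prop}

\begin{proof}
Set
$$J=2\sum_k\int\Big[b_k\Im(\bar\ve_k\ve_k')+a_k\eta_kS_k'\Big].$$
Proposition~\ref{orbital} gives $|J|\le CA\delta^2$. So it suffices to prove $\dot J\ge c\cD^2-C\cN^2$.

We write $\cE$ for any term bounded by $C\cN(\cD+\cN)$. By \eqref{weights}, this covers the integral of $e^{-2\kappa|x|}|\ve|(|\ve|+|\ve'|)$.

\medskip\noindent{\it Step 1: the identity.} In the moving frame,
$$j_k=2\Im(\bar\ve_k\ve_k')+2u_k^2(q_k/u_k)',$$
and on the dense side $j_k=2\eta_kS_k'+2u_k^2S_k'$. Hence
$$J=\int\Big[aj-2\sum_ku_k^2\big(b_k(q_k/u_k)'+a_kS_k'\big)\Big].$$
The expressions $\cT-1$, $j$, \eqref{qeq} and \eqref{Seq} vanish at the relevant ends of the line. So we may integrate by parts:
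$$\dot J=\int a'(\cT-1-\dot\alpha j)+2\sum_k\int\Big[(b_ku_k^2)'\,\frac{\partial_tq_k+\dot\theta_ku_k}{u_k}+(a_ku_k^2)'(\partial_tS_k+\dot\theta_k)\Big].$$
Insert \eqref{qeq}, \eqref{Seq} and \eqref{stress}. The terms containing $\Gamma_k$, other than those with the product $\Gamma_kp_k$, add up to
$$2\sum_k\int\big[a'u_k^2-(au_k^2)'\big]\Gamma_k=-2\sum_k\int aV_k'\eta_k .$$

The remaining linear terms cancel. Indeed, if $u''=Vu$, then for any weight $b$ the function $Y=(bu^2)'/u=b'u+2bu'$ satisfies $Y''-VY=b'''u+4(b'u')'+2bV'u$. This gives
$$\int\big[8b'u'z'-2b'''uz-4bV'uz\big]+2\int Y(z''-Vz)=0 .$$
We use this with $(b,z)=(b_k,p_k)$ and with $(b,z)=(a_k,v_k)$. In the two cases we have, respectively,
\begin{align*}
\eta_k&=2u_kp_k+|\ve_k|^2,&|\phi_k'|^2-u_k'^2&=2u_k'p_k'+|\ve_k'|^2,\\
\eta_k&=2u_kv_k+v_k^2,&|\phi_k'|^2-u_k'^2&=2u_k'v_k'+v_k'^2+r_k^2S_k'^2 .
\end{align*}
The result is $\dot J=I+\sum_k(B_k+H_k+M_k)$, where
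\begin{align*}
I&=\int\zeta^2\sum_{k,l}g_{kl}\eta_k\eta_l-2\sum_k\int(b_k'u_k+2b_ku_k')\Gamma_kp_k,\\
B_k&=\int\Big[4b_k'|\ve_k'|^2-(b_k'''+2b_kV_k')|\ve_k|^2\Big],\\
H_k&=\int\Big[4a_k'(v_k'^2+r_k^2S_k'^2)-(a_k'''+2a_kV_k')v_k^2\Big]\\
&\qquad-2\int(a_ku_k^2)'\Big[\frac{v_k(v_k''-V_kv_k)}{u_kr_k}+S_k'^2\Big],\\
M_k&=\dot\alpha\int\Big[-2b_k'\Im(\bar\ve_k\ve_k')+2b_k'u_k'q_k+4b_ku_k'q_k'-2a_k'\eta_kS_k'+4a_ku_ku_k'S_k'\Big]\\
&\qquad-2\dot\theta_k\int(b_k'u_k+2b_ku_k')p_k .
\end{align*}
Note that $\zeta^2\Im(\bar\ve_k\ve_k')=\Im\big(\overline{\zeta\ve_k}\,(\zeta\ve_k)'\big)$. By \eqref{co} and \eqref{compare}, both integrals in $M_k$ are then $O(\cD+\cN)$. So \eqref{mod} gives $M_k=\cE$.

\medskip\noindent{\it Step 2: the dilute side.} We have $b_k'=(1-\chi_k)\zeta^2-a\chi_k'$ and
$$\int(1-\chi_k)\zeta^2|\ve_k'|^2=\int(1-\chi_k)|(\zeta\ve_k)'|^2+\int\big[(1-\chi_k)\zeta\zeta''-\chi_k'\zeta\zeta'\big]|\ve_k|^2 .$$
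Since $4\zeta\zeta''=(\zeta^2)''$ for $|x|\ge1$, it follows that
$$B_k=4\int(1-\chi_k)|(\zeta\ve_k)'|^2-4\int a\chi_k'|\ve_k'|^2+\cE .$$

\medskip\noindent{\it Step 3: the dense side.} Take $k=1$ and drop the index on $u,v,r,S$. Integrating the term with $v''$ by parts gives
\begin{align*}
H_1={}&\int a_1'\Big[\Big(4+\frac{2u^2}{r^2}\Big)v'^2+(4r^2-2u^2)S'^2\Big]+4\int a_1uu'\Big(\frac{v'^2}{r^2}-S'^2\Big)\\
&+\int\Big(\frac{2a_1''u}{r}vv'-a_1'''v^2\Big)+\cE .
\end{align*}
Put $X=v'^2+r^2S'^2$. For small $\delta$ the first integral is at least $\int\chi_1\zeta^2X$.

The second term is bounded by $C_1\int\chi_1e^{-2\kappa x}X$, with $C_1$ depending only on $U$. We fix $R_0$ so that $C_1e^{-\kappa R_0}\le\frac12$. This term is then at most $\frac12\int\chi_1\zeta^2X$ in size.

For $x\ge R_1$ we have $|a_1''|+|a_1'''|\le C\zeta^2/A$, so the third integral is $O(\cD^2/A)+\cE$. With \eqref{compare} we conclude that
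$$H_k\ge\frac14\int\chi_k\zeta^2|\ve_k'|^2-\frac CA\cD^2+\cE .$$
On the support of $\chi_k'$ we have $0\le4a\chi_k'\le\frac1{16}$ and
$$4(1-\chi_k)|(\zeta\ve_k)'|^2+\tfrac14\chi_k\zeta^2|\ve_k'|^2\ge\tfrac18|\ve_k'|^2-4|\ve_k|^2 .$$
So the negative term in $B_k$ is absorbed, up to $\cE$, by half of the positive terms in $B_k+H_k$.

\medskip\noindent{\it Step 4: the interaction.} The second integral in $I$ is $\cE$, and so is the part of the first integral over $[-R_1,R_1]$. For $x\ge R_1$,
$$\sum_{k,l}g_{kl}\eta_k\eta_l\ge\tfrac12g_{11}\eta_1^2-C\eta_2^2\ge cv_1^2-Cu_2^2|\ve_2|^2-C|\ve_2|^4 .$$
For the quartic term we use an integration by parts from \cite{KMM}. With $f=\zeta\ve_2$ and integrals over $(R_1,\infty)$,
$$\int e^{2x/A}|f|^4\le2A\int e^{2x/A}|f|^3|f'|\le2A\|\ve_2\|_{L^\infty(R_1,\infty)}\Big(\int e^{2x/A}|f|^4\Big)^{1/2}\Big(\int|f'|^2\Big)^{1/2}.$$
Thus $\int_{R_1}^\infty\zeta^2|\ve_2|^4\le CA^2\delta^2\cD^2$. The region $x\le-R_1$ is symmetric.

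Altogether, $\dot J\ge(c-C/A-CA^2\delta^2)\cD^2-C\cN(\cD+\cN)$. Taking $A$ large and then $\delta$ small finishes the proof.
\end{proof}

\section{Asymptotic Stability}

We now need the reverse estimate: $\cN$ must be small compared with $\cD$, on average in time. We obtain it one frequency at a time. For $B>0$ let
$$[p,q]_B^2=\int_{-B}^B\big(|p'|^2+|q'|^2\big)+\int_0^B|p_1|^2+\int_{-B}^0|p_2|^2 .$$

\begin{lemma}\label{freq}
Assume {\rm(S)}, and let $\nu>0$. For all sufficiently large $B$ the following holds. Let $\tau\in\RR$, $\lambda\in\CC$, $\vartheta\in\CC^2$, and let $p,q\in H^1((-B,B);\CC^2)$ satisfy \eqref{orth} and
\begin{equation}\label{ode}
i\tau p=L_-q+\lambda U'+F,\qquad i\tau q=-L_+p-\vartheta:U+G\qquad\text{on }(-B,B).
\end{equation}
Then
$$\int_{-B}^Be^{-\kappa|x|}\big(|p|^2+|q|^2\big)\le\nu\,[p,q]_B^2+B\int_{-B}^B\big(|F|^2+|G|^2\big).$$
\end{lemma}

\begin{proof}
Suppose there is a sequence of counterexamples with $B\to\infty$, normalized so that the left side equals one. Then $[p,q]_B^2\le1/\nu$ and $F,G\to0$ in $L^2$. Moreover $|p|+|q|\le C(1+|x|)^{1/2}$ uniformly. So a subsequence converges locally uniformly to a nonzero pair $(p,q)$ that satisfies \eqref{orth} and $[p,q]_\infty<\infty$.

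Pairing \eqref{ode} with the test functions in \eqref{orth} shows that $\lambda$ and $\vartheta$ are bounded. If $|\tau|\to\infty$, dividing \eqref{ode} by $\tau$ shows that the limit is zero, which is false. We may therefore assume that the limit solves \eqref{ode} on $\RR$ with $F=G=0$.

Suppose $\tau\neq0$. Put $\tilde p=p-\lambda U'/(i\tau)$ and $\tilde q=-i\big(q+\vartheta:U/(i\tau)\big)$. Then $L_+\tilde p=\tau\tilde q$ and $L_-\tilde q=\tau\tilde p$, with $\tilde p',\tilde q'\in L^2$. Apply (S) to the real and imaginary parts, changing the sign of $\tilde q$ if $\tau<0$. This gives $\tilde p=\tilde q=0$. Now \eqref{orth} forces $\lambda=0$ and $\vartheta=0$, so $p=q=0$.

Suppose $\tau=0$. Since $L_-(xU)=-2U'$, the function $q_k-\frac\lambda2xu_k$ is a combination of $u_k$ and $u_k\int_0^xu_k^{-2}$. The latter grows exponentially on the dilute side, so it does not occur. Then $q'\in L^2$ forces $\lambda=0$, and \eqref{orth} gives $q=0$.

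Next, test the first row of $L_+p=-\vartheta:U$ against a bump function translated to $+\infty$. Since $p_1\in L^2(0,\infty)$, we get $\vartheta_1=0$. Likewise $\vartheta_2=0$, so $L_+p=0$. On its dilute side, $p_k$ grows at most polynomially, $V_k$ has a positive limit, and $-p_k''+V_kp_k$ decays exponentially. Hence $p\in H^1$, so $p$ is a multiple of $U'$, and $p=0$ by \eqref{orth}. In both cases we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
The parameters will be chosen in the order $\nu,B,A,\delta$. We require $A\ge\max\{A_0,B,e^{\kappa B/2}\}$.

On $(-B,B)$ we then have $\zeta\ge c$ and $A^{-1}\|\ve\|_{L^2(-B,B)}\le\cN$. On the dense side, $|p_k|\le C(|v_k|+|\ve_k|^2)$. So, for $\delta$ small depending on $B$, the perturbation and the remainders in \eqref{pq} satisfy
$$[p,q]_B^2\le C(\cD^2+\cN^2),\qquad\|(F,G)\|_{L^2(-B,B)}^2\le C_B\delta^2(\cD^2+\cN^2),$$
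with $C$ independent of $A$ and $B$. By \eqref{weights},
$$\int_{|x|>B}e^{-\kappa|x|}|\ve|^2\le Ce^{-\kappa B/2}(\cD^2+\cN^2).$$

Let $\xi(t)$ be a smooth cutoff equal to $1$ on $[-T,T]$ and supported in $[-T-1,T+1]$, with $0\le\xi\le1$ and $|\xi'|\le2$. The Fourier transform in time of $\xi\cdot(p,q)$ satisfies \eqref{orth} and \eqref{ode} for almost every $\tau$. Its source is the transform of $\xi\cdot(F,G)+\xi'\cdot(p,q)$, and the last term has squared $L^2$ norm at most $C_B\delta^2$.

Define
$$X_T=\int_{-T-1}^{T+1}\cN^2\,dt,\qquad Y_T=\int_{-T-1}^{T+1}(\cD^2+\cN^2)\,dt .$$
Lemma~\ref{freq}, Plancherel's theorem and the bound $\cN\le C\delta$ give
$$X_T\le\big(C\nu+Ce^{-\kappa B/2}+C_B\delta^2\big)Y_T+C_B\delta^2 .$$
Proposition~\ref{virial} gives $Y_T\le(C_0+1)X_T+C_0A\delta^2$. Choose the parameters so that the coefficient of $Y_T$ above is at most $1/(2C_0+2)$. Then $Y_T\le C\delta^2$ for all $T$. Together with \eqref{weights} and \eqref{mod}, this is \eqref{A2}.

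Finally, let $\varphi\in C_c^\infty(\RR)$. The function $t\mapsto\|\varphi\ve(t)\|_{L^2}^2$ is integrable by \eqref{A2}. It is Lipschitz, because $\ve$ is bounded in $H^1_{\rm loc}$ and $\partial_t\ve$ is bounded in $H^{-1}_{\rm loc}$. So it tends to zero as $t\to\pm\infty$. Interpolation with the $H^1_{\rm loc}$ bound, together with \eqref{mod}, gives \eqref{A3}.
\end{proof}

\section{Domain walls near the miscibility threshold}

Theorem~\ref{main} follows from Theorem~\ref{criterion} and the next result.

\begin{prop}\label{weak}
For every compact $K\subset(0,\infty)^2$ there is $h_0>0$ such that {\rm(S)} holds for every domain wall with $(g_{11},g_{22})\in K$ and $0<h<h_0$.
\end{prop}

\begin{proof}
Suppose (S) fails along a sequence with $h\to0$ and with $\mu_1,\mu_2$ converging to positive limits. By exchanging the components and reflecting $x$, we may assume $\mu_1\ge\mu_2$. We take $hx$ as the new variable, call it $x$ again, divide $V_k$ and $L_\pm$ by $h^2$, and put $\Omega=\omega/h^2$. We translate so that $\mu_1u_1^2(0)=\mu_2u_2^2(0)$. We pass to subsequences freely. Constants are uniform along the sequence unless stated otherwise.

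\medskip\noindent{\it Step 1: the profile.} Let $n=h^{-2}(1-\mu_1u_1^2-\mu_2u_2^2)$ and $b=(\mu_1u_1,\mu_2u_2)$. The profile equation and its first integral read
$$u_k''=V_ku_k,\quad V_1=u_2^2-\mu_1n,\quad V_2=u_1^2-\mu_2n,\qquad|U'|^2=\tfrac12h^2n^2+u_1^2u_2^2 .$$
Consequently
$$-h^2n''+2|b|^2n=2\sum_k\mu_ku_k'^2+2(\mu_1+\mu_2)u_1^2u_2^2\le C(h^2n^2+u_1^2u_2^2).$$

In the original variable, a test function of width $1/h$ with $n=0$ gives $E(U)\le Ch$. Also $U$ is bounded, by monotonicity. So $h^2n\to0$ in $H^1$ of the original variable, and hence uniformly. In particular $|b|\ge c$. The maximum principle gives first $n\ge0$, and then
\begin{equation}\label{nbound}
0\le n(x)\le C\int h^{-1}e^{-c|x-s|/h}\,u_1^2u_2^2(s)\,ds .
\end{equation}
Thus $n$ and $U''$ are bounded. So $U$ converges in $C^1_{\rm loc}$ and $n$ converges weakly-$*$.

In the limit, $\sigma:=\mu_1u_1^2=1-\mu_2u_2^2$ is nondecreasing, $\sigma(0)=\frac12$, and $|U'|=u_1u_2$. This means that
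\begin{equation}\label{sigma}
\sigma'=\frac{2w}{\sqrt d},\qquad\text{where}\quad w=\sigma(1-\sigma),\quad d=\mu_1\sigma+\mu_2(1-\sigma).
\end{equation}
So the limit profile is smooth, and $\sigma$ increases from $0$ to $1$.

By monotonicity and \eqref{nbound}, there is a fixed $x_0$ such that $V_2\ge c$ for $x\ge x_0$ and $V_1\ge c$ for $x\le-x_0$, once $h$ is small. Therefore $u_1u_2$, $n$, $U'$ and $U''$ are $O(e^{-3\lambda|x|})$ for a fixed $\lambda>0$.

\medskip\noindent{\it Step 2: a rotating frame.} We have $L_+=\tilde L+2h^{-2}\,b\otimes b$, where
$$\tilde L=L_-+2u_1u_2\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
Let ${\bf p}=(p_\pl,p_\perp)$ and ${\bf q}=(q_\pl,q_\perp)$ be the coordinates of $p$ and $q$ in the orthonormal frame $b/|b|$, $(-\mu_2u_2,\mu_1u_1)/|b|$. Put $Z=({\bf p},{\bf q})$. Then $Z'\in L^2$, and
\begin{equation}\label{frame}
\begin{aligned}
-{\bf p}''+\operatorname{diag}(m,m_\perp){\bf p}+f&=\Omega{\bf q},&\qquad f&=2\beta{\bf J}{\bf p}'+\Pi_+{\bf p},\\
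-{\bf q}''+\operatorname{diag}(0,m_\perp){\bf q}+g&=\Omega{\bf p},&g&=2\beta{\bf J}{\bf q}'+\Pi_-{\bf q}.
\end{aligned}
\end{equation}
Here $m=2|b|^2/h^2$, the matrix ${\bf J}$ is constant and antisymmetric, and $\beta$ is the angular velocity of the frame. The function $m_\perp$ is a smooth step, equal to $1/\mu_1$ for $x\ge1$ and to $1/\mu_2$ for $x\le-1$. By Step 1,
$$|\beta|+|\Pi_\pm|+|m'|/m\le Ce^{-3\lambda|x|}.$$

We record the behavior at $+\infty$ for fixed small $h$; the other end is the same. Since $|Z|=O(x^{1/2})$, the pairs $(p_\pl,q_\pl)$ and $(p_\perp,q_\perp)$ solve constant coefficient systems with sources in $e^{-2\lambda x}L^2$. We use variation of constants, and note that $Z'\in L^2$ rules out growing and oscillating modes.

For the first pair, two characteristic roots are nonzero and imaginary, and two are real with modulus larger than $\sqrt{m(\infty)}>2\lambda$. So $p_\pl,q_\pl$ and their derivatives are $O(e^{-2\lambda x})$.

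For the second pair, the functions $p_\perp\pm q_\perp$ solve scalar equations with potentials $1/\mu_1\mp\Omega$. So $p_\perp'$, $q_\perp'$ and $p_\perp-q_\perp$ decay exponentially. The sum $p_\perp+q_\perp$ does too, unless $\Omega=1/\mu_1$, in which case it has a finite limit.

These facts justify the integrations by parts below. We have $\Omega u_kp_k=-(u_kq_k'-u_k'q_k)'$. Scaling of the profile equation gives $L_+(U+xU')=2h^{-2}b$. Therefore
\begin{equation}\label{constraints}
\int u_kp_k=0\quad(k=1,2),\qquad\int q\cdot(U+xU')=0 .
\end{equation}

\medskip\noindent{\it Step 3: uniform estimates.} Normalize so that $\int e^{-\lambda|x|}|Z|^2=1$. For a weight $a$, multiply the two parallel rows of \eqref{frame} by $2(ap_\pl)'$ and $2aq_\pl'$. Multiply the other two by $2ap_\perp'+a'p_\perp$ and $2aq_\perp'+a'q_\perp$. The terms with $\Omega$ form exact derivatives, and we obtain
\begin{multline}\label{R1}
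\int\Big[a'(3p_\pl'^2+q_\pl'^2)+(a'm-am'-a''')p_\pl^2\Big]=-2\int\Big[(ap_\pl)'f_\pl+aq_\pl'g_\pl\Big],
\end{multline}
\begin{multline}\label{R2}
\int\Big[2a'(p_\perp'^2+q_\perp'^2)-(\tfrac12a'''+am_\perp')(p_\perp^2+q_\perp^2)\Big]\\
=-\int\Big[(2ap_\perp'+a'p_\perp)f_\perp+(2aq_\perp'+a'q_\perp)g_\perp\Big].
\end{multline}

First take $a=x\exp(k_0\tanh^2\lambda x)$, with $k_0$ fixed and so large that $a'\ge2|am'|/m$. Then $a'\ge1$, and $a'',a'''$ are $O(e^{-\lambda|x|})$. The boundary terms vanish. This is so even at a threshold, where the only term in doubt is $am_\perp(p_\perp-q_\perp)^2$.

Add \eqref{R1} and \eqref{R2}. The terms on the right that are quadratic in $Z'$ cancel, because ${\bf J}$ is antisymmetric. Hence $\|Z'\|_{L^2}^2\le C\int e^{-\lambda|x|}|Z|(|Z|+|Z'|)$, and so $\|Z'\|_{L^2}\le C$.

Next use \eqref{R1} alone, with $a=\sinh(\lambda x)\exp(k_0\tanh^2\lambda x)$ and again $k_0$ so large that $a'\ge2|am'|/m$. The right side is now bounded, and $|a'''|\le Ca'\le a'm/4$ for small $h$. Therefore
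\begin{equation}\label{decay}
\int\cosh(\lambda x)\big(p_\pl'^2+q_\pl'^2+h^{-2}p_\pl^2\big)\le C,\qquad|p_\pl|+|q_\pl|\le Ce^{-\lambda|x|/2}.
\end{equation}
It follows that $Z$ converges locally uniformly to a nonzero limit with $Z'\in L^2$, $p_\pl=0$ and $|q_\pl|\le Ce^{-\lambda|x|/2}$.

The perpendicular coordinates of $U$ and of $(u_1,0)$ are $O(u_1u_2)$. So, by dominated convergence, the limit also satisfies \eqref{constraints}.

\medskip\noindent{\it Step 4: $\Omega$ is bounded.} Suppose $\Omega\to\infty$. Dividing the perpendicular rows by $\Omega$ gives $p_\perp=q_\perp=0$ in the limit. So $z=\lim q_\pl$ is nonzero.

Let $y$ be the weak $L^2$ limit of $p_\pl/h$. Multiplying the first parallel row by $h$ shows that $h\Omega$ has a finite limit $\tau$, and that $2|b|^2y=\tau z$. The second parallel row then becomes
$$-z''+\Pi z=\frac{\tau^2}{2|b|^2}\,z,\qquad\Pi=O(e^{-3\lambda|x|}).$$
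At $+\infty$ this is an exponentially small perturbation of $z''+\tau^2z/(2\mu_1)=0$. So no nonzero solution tends to zero there. This contradicts \eqref{decay}.

\medskip\noindent{\it Step 5: the limit problem.} From now on all symbols denote their limits, and $0\le\Omega<\infty$. Since $b\cdot U'=0$, we can write $p=AU'$ for a scalar function $A$. The limit equations are
$$L_-q=\Omega p,\qquad U'\cdot(\tilde Lp-\Omega q)=0 .$$
Differentiating the profile equation gives $\tilde LU'=n'b$. So the second equation is $-(|U'|^2A')'=\Omega\,U'\cdot q$.

Write $q_k=u_k\varphi_k$. The first equation says $-(u_k^2\varphi_k')'=\Omega Au_ku_k'$. Hence $\sigma\varphi_1'+(1-\sigma)\varphi_2'$ is constant. It belongs to $L^2$, so it vanishes. Define
$$M=\sigma\varphi_1'=-(1-\sigma)\varphi_2',\qquad P=\mu_1^{-1/2}wA',\qquad\varphi=\frac{\varphi_1}{\mu_1}-\frac{\varphi_2}{\mu_2}.$$
Using $|U'|^2=w/(\mu_1\mu_2)$ and $U'\cdot q=\sigma'\varphi/2$, we find
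\begin{equation}\label{first}
M'=-\tfrac12\Omega\sigma'A,\qquad P'=-\tfrac12\sqrt{\mu_1}\,\mu_2\Omega\sigma'\varphi,\qquad\varphi'=\frac{d\,M}{\mu_1\mu_2w}.
\end{equation}
Take $\sigma\in(0,1)$ as the variable, and put $\Lambda=\mu_1\Omega$ and $\vartheta=d/\mu_1\in(0,1]$. By \eqref{sigma},
\begin{equation}\label{dual}
-4w^2M_{\sigma\sigma}=\Lambda\vartheta^{1/2}P,\qquad-4w^2P_{\sigma\sigma}=\Lambda\vartheta^{3/2}M .
\end{equation}
Now set $\sigma=\frac12(1+\tanh s)$, so that $ds/dx=d^{-1/2}$, and write $(M,P)=\sqrt w\,(\tilde M,\tilde P)$. Then
\begin{equation}\label{dual2}
-\tilde M_{ss}+\tilde M=\Lambda\vartheta^{1/2}\tilde P,\qquad-\tilde P_{ss}+\tilde P=\Lambda\vartheta^{3/2}\tilde M .
\end{equation}
The definitions give $|\tilde M|+|\tilde P|\le C(|Z|+|Z'|)$. With \eqref{dual2}, this implies $|\tilde M|+|\tilde P|=O(|s|^{1/2})$ at infinity. In particular $M$ and $P$ vanish at $\sigma=0$ and $\sigma=1$.

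\medskip\noindent{\it Step 6: $M=P=0$.} Suppose $(M,P)\ne0$, and consider first $\Lambda>1$. The limit solves the perpendicular rows of \eqref{frame}, so, as in Step 2, $Z\to0$ at $+\infty$. Hence $\tilde M,\tilde P\to0$ there.

The characteristic roots of \eqref{dual2} at $+\infty$ are $\pm i\sqrt{\Lambda-1}$ and $\pm\sqrt{\Lambda+1}$, and the coefficients converge exponentially. By Levinson's theorem \cite[Ch.~3, Theorem 8.1]{CL}, there is a basis of solutions asymptotic to the corresponding exponential solutions. So $\tilde P/\tilde M\to-1$, and we may assume that $M$ and $-P$ are positive near $\sigma=1$.

By \eqref{dual}, both functions are convex as long as both are positive. They vanish at $\sigma=1$, so they keep increasing as $\sigma$ decreases. Thus they cannot vanish at $\sigma=0$, a contradiction.

Now let $\Lambda\le1$. By Kato's inequality and \eqref{dual2},
$$\big(|\tilde M|+|\tilde P|\big)_{ss}\ge(1-\Lambda\vartheta^{3/2})|\tilde M|+(1-\Lambda\vartheta^{1/2})|\tilde P|\ge0 .$$
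A convex function of sublinear growth is constant, and here the constant is positive. This forces $\Lambda=1$ and $\vartheta\equiv1$, that is, $\mu_1=\mu_2$. Then \eqref{dual2} shows that $\tilde M=\tilde P$ is a nonzero constant.

This is a true threshold resonance of the limit equations, and we exclude it with the second identity in \eqref{constraints}. The function $Y=U\cdot q=|U|q_\pl$ decays exponentially, and $Y'=\sigma'\varphi=2U'\cdot q$. By \eqref{first}, $Y$ is a nonzero multiple of $P$, so it has one sign. But
$$0=\int q\cdot(U+xU')=\int\big(Y+\tfrac12xY'\big)=\tfrac12\int Y,$$
a contradiction. Thus $M=P=0$.

\medskip
It follows that $A,\varphi_1,\varphi_2$ are constant. The first identity in \eqref{constraints} gives $A=0$. The decay of $q_\pl$ at both ends gives $\varphi_1=\varphi_2=0$. So $Z=0$, contrary to Step 3.
\end{proof}

\section{Motion of the Domain Wall}

This section uses only Section 2. The idea is to test \eqref{cons} against functions that travel at the sound speeds. By \eqref{co} and $|j_k|\le2|\phi_k||y_k|$,
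\begin{equation}\label{L1}
\|\eta_k\|_{L^2}+\|j_k\|_{L^2}+\|\eta_1\|_{L^1(-\infty,0)}+\|\eta_2\|_{L^1(0,\infty)}\le C\delta .
\end{equation}
Let $H\ge0$ be smooth, with $H=1$ on $(-\infty,1]$ and $H=0$ on $[2,\infty)$.

\begin{proof}[Proof of Theorem~\ref{motion}]
{\it Step 1: the square root bound.} Fix $s<t$. Let $L=1+t-s$ and $H_L(x)=H((x-\alpha(s))/L)$. By \eqref{mod}, $|\alpha-\alpha(s)|\le L$ on $[s,t]$. By \eqref{cons} and \eqref{L1},
$$\Big|\frac d{dt}\int H_L|\psi_1|^2\Big|\le C\delta L^{-1/2},\qquad\int H_L|\psi_1|^2=\int H_L\,u_1^2(x-\alpha)+O(\delta L^{1/2}).$$
For $\alpha$ in this range, the last integral has derivative at most $-u_1^2(0)$ with respect to $\alpha$. Hence $|\alpha(t)-\alpha(s)|\le C\delta L^{1/2}$.

For the phase, take $\varphi\in C_c^\infty(1,2)$ with $\int\varphi=1$, and set $\varphi_L=L^{-1}\varphi(\cdot/L)$. Test \eqref{Seq} against $\varphi_L$ and integrate the term with $v_1''$ by parts. This gives
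$$\Big|\frac d{dt}\Big(\theta_1+\int\varphi_LS_1\Big)\Big|\le C\delta L^{-1/2}.$$
Since $|\int\varphi_LS_1|\le C\delta L^{1/2}$, we obtain \eqref{sqrt}.

\medskip\noindent{\it Step 2: the formula.} For $t\le1$ the claim follows from \eqref{sqrt} and \eqref{L1}. Fix $T\ge1$ and put $R=T^{2/3}$. By Step 1, $|\alpha|\le C\delta\sqrt T\le R/2$ on $[0,T]$. In the original frame, define
$$H_1=H\Big(\frac{x-c_1(T-t)}R\Big),\qquad H_2=H\Big(\frac{-x-c_2(T-t)}R\Big),$$
$$I(t)=\int(H_1+H_2-1)j-c_1\int H_1(|\psi_1|^2-u_1^2)+c_2\int H_2(|\psi_2|^2-u_2^2).$$
Since $\partial_tH_1=c_1\partial_xH_1$ and $\partial_tH_2=-c_2\partial_xH_2$, the laws \eqref{cons} give
\begin{align*}
\dot I={}&\int\partial_xH_1\,\big[\cT-1-c_1^2(|\psi_1|^2-u_1^2)+c_1j_2\big]\\
&+\int\partial_xH_2\,\big[\cT-1-c_2^2(|\psi_2|^2-u_2^2)-c_2j_1\big].
\end{align*}
In \eqref{stress} we have $2\sum_ku_k^2\Gamma_k=\sum_k(c_k^2+2V_k)\eta_k$. So, on $x\ge R$, the first bracket equals $-(\eta_1+\eta_2)''(x-\alpha)$ plus a remainder. Each term of the remainder is of one of two kinds:
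\begin{itemize}
\item quadratic in $\ve'$, $v$ and $\ve_2$;
\item linear in $\ve$, $\ve'$ or $\alpha$, with an exponentially decaying coefficient.
\end{itemize}
By \eqref{co}, the remainder has $L^1(R,\infty)$ norm at most $C\delta^2+C\delta\sqrt Te^{-\kappa R/2}$. The second bracket is symmetric. Hence
$$|I(T)-I(0)|\le CT\big(\delta R^{-5/2}+\delta^2R^{-1}+\delta\sqrt Te^{-\kappa R/2}\big)\le C\delta T^{1/3}.$$

At $t=0$ the cutoffs differ from sharp ones only on intervals of length $2R$. So \eqref{L1} gives $I(0)=z_0\mathcal A(T)+O(\delta\sqrt R)$. At $t=T$ we use \eqref{L1} together with
$$\int\big(u_1^2(x-\alpha)-u_1^2(x)\big)dx=-\frac\alpha{\mu_1},\qquad\int\big(u_2^2(x-\alpha)-u_2^2(x)\big)dx=\frac\alpha{\mu_2}.$$
This gives $I(T)=z_0\alpha(T)+O(\delta\sqrt R)$. Since $\sqrt R=T^{1/3}$, the proof is complete.
\end{proof}

To verify Remark~\ref{sharp}, take $\Psi_0=e^{iS}U$ with $S(x)=\int_0^xf$, where $f\in L^2$ is real and supported in $[1,\infty)$. Then $\rho(\Psi_0,U)\le C\|f\|_{L^2}$ and $\alpha(0)=0$, while
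$$\delta^2=\int|U|^2f^2,\qquad\mathcal A(t)=\frac2{z_0}\int_0^{c_1t}|U|^2f .$$
If $f$ is a positive constant on $[1,c_1T]$ and zero elsewhere, then $\mathcal A(T)\ge c\delta\sqrt T$ for large $T$. If $f$ is a small positive multiple of $x^{-1/2-\nu}$ on $[1,\infty)$, then $\mathcal A(t)$ grows like $t^{1/2-\nu}$. In both cases $\mathcal A$ dominates the error $C\delta(1+t)^{1/3}$ for large times.

\begin{thebibliography}{99}
\bibitem{AS} A. Aftalion and C. Sourdis, Interface layer of a two-component Bose--Einstein condensate, arXiv:1509.08328.
\bibitem{ABCP} S. Alama, L. Bronsard, A. Contreras and D. E. Pelinovsky, Domain walls in the coupled Gross--Pitaevskii equations, Arch. Ration. Mech. Anal. 215 (2015), 579--610; arXiv:1309.1222.
\bibitem{BGS} F. B\'ethuel, P. Gravejat and D. Smets, Asymptotic stability in the energy space for dark solitons of the Gross--Pitaevskii equation, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
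\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi and T.-P. Tsai, Spectra of linearized operators for NLS solitary waves, arXiv:math/0611483.
\bibitem{CL} E. A. Coddington and N. Levinson, Theory of Ordinary Differential Equations, McGraw-Hill, 1955.
\bibitem{CGP} C. Collot, P. Germain and E. Pacherie, Absence of embedded spectrum for nonlinear Schr\"odinger equations linearized around one dimensional ground states, arXiv:2503.02957.
\bibitem{CPP} A. Contreras, D. E. Pelinovsky and M. Plum, Orbital stability of domain walls in coupled Gross--Pitaevskii systems, SIAM J. Math. Anal. 50 (2018), 810--833.
\bibitem{CM} S. Cuccagna and M. Maeda, The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$, arXiv:2404.14287.
\bibitem{FSS} A. Farina, B. Sciunzi and N. Soave, Monotonicity and rigidity of solutions to some elliptic systems with uniform limits, arXiv:1704.06430.
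\bibitem{Ge} P. G\'erard, The Cauchy problem for the Gross--Pitaevskii equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 23 (2006).
\bibitem{GS} P. Gravejat and D. Smets, Asymptotic stability of the black soliton for the Gross--Pitaevskii equation, Proc. Lond. Math. Soc. 111 (2015).
\bibitem{HM} J. Holmer and N. Malik, Direct virial estimates and asymptotic stability of gray solitons, arXiv:2611.40174.
\bibitem{Kim} T. Kim, Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations, arXiv:2610.26111.
\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes, J. Eur. Math. Soc. 24 (2022).
\bibitem{Ma} Y. Martel, Asymptotic stability of solitary waves for the 1D cubic-quintic Schr\"odinger equation with no internal mode, arXiv:2110.01492.
\bibitem{So} C. Sourdis, On the weak separation limit of a two-component Bose--Einstein condensate, arXiv:1611.04470.
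\bibitem{Zh} P. E. Zhidkov, Korteweg--de Vries and Nonlinear Schr\"odinger Equations: Qualitative Theory, Lecture Notes in Math. 1756, Springer, 2001.
\end{thebibliography}

\end{document}
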